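\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\newtheorem*{dfn}{Definition}
\newtheorem{pr}{Proposition}[subsection]
\newtheorem{lem}[pr]{Lemma}
\newtheorem{df}[pr]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\dd}{\mathrm d}
\newcommand{\mon}{\mathrm{mon}}
\title{Latt\`es maps and the rigidity of stable algebraic families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend McMullen's rigidity theorem to holomorphic maps of $\PP^k(\C)$, in every dimension and every degree. An algebraic family without bifurcations is either isotrivial, or has a Latt\`es factor whose torus varies with the parameter. For $k=2$ we obtain the complete list of non-isotrivial stable families: they consist of Latt\`es maps, or of suspensions of one-dimensional Latt\`es maps. We also show that postcritically finite maps without Latt\`es factor can be defined over a number field. The proof attaches an invariant algebraic foliation to a deformation with constant multipliers, and builds an abelian variety from the least expanded directions of its leaves.
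\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Let $k\ge1$ and $d\ge2$. We denote by $\Hol_d$ the space of holomorphic maps of $\PP^k=\PP^k(\C)$ of algebraic degree $d$. Its quotient $\mathcal M_d$ by conjugation is an affine variety defined over $\Q$ (\cite{Le}). A map $f\in\Hol_d$ has an equilibrium measure $\mu$, with support $J^*$, and we write $L(f)$ for the sum of its Lyapunov exponents. Following Berteloot, Bianchi and Dupont \cite{BBD}, a holomorphic family $(f_\lambda)_{\lambda\in\Lambda}$ is \emph{stable} if $L(f_\lambda)$ is pluriharmonic. This is equivalent to the local holomorphic motion of all repelling cycles contained in $J^*$ (\cite{BBD,BB}, see \cite[Theorem 1.2]{BJX}). For $k=1$ it is the stability of Ma\~n\'e, Sad, Sullivan \cite{MSS} and Lyubich \cite{Ly}.

An \emph{algebraic family} is a morphism from a smooth irreducible quasi-projective variety $\Lambda$ to $\Hol_d$. It is \emph{isotrivial} if all its members are conjugate. In dimension one, McMullen \cite{Mc} proved that a stable algebraic family is isotrivial or consists of flexible Latt\`es maps. Consequently, apart from these maps, the multipliers determine a conjugacy class up to finitely many choices. He shows that a non-isotrivial stable family is postcritically finite and then applies Thurston's rigidity theorem \cite{DH}. Ji and Xie \cite{JX1} gave another proof, based on homoclinic orbits.

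When $k\ge2$, bifurcations can fill open sets (Dujardin \cite{Du}), and Biebler \cite{Bi} found such sets near every Latt\`es map of $\PP^2$ of sufficiently high degree. On the side of stability, a connected stable family containing a Latt\`es map consists of Latt\`es maps (\cite{BBD}). Gauthier, Taflin and Vigny \cite{GTV} proved that the multipliers determine a \emph{generic} class up to finitely many choices (see also \cite{GT}). Their work confines the non-isotrivial stable algebraic families to a proper subvariety of $\mathcal M_d$, and they single out the description of this subvariety as one of the main questions of the theory. Ingram \cite{In} proved rigidity for some special classes of postcritically finite maps. As Ji and Xie point out in \cite{JX2}, no counterpart of McMullen's classification was known for $k\ge2$.

Both the statement and the proof have to change. Let $[P_\lambda:Q_\lambda]$ be a flexible Latt\`es family on $\PP^1$, and let $R$ be any fixed homogeneous map of $\C^{k-1}$ of the same degree, with $R^{-1}(0)=\{0\}$. The family
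\[
[P_\lambda(x_0,x_1):Q_\lambda(x_0,x_1):R(x_2,\dots,x_k)]
\]
is stable, since it lifts to a product on $\C^{k+1}$ and so $L$ is constant. Its members are not Latt\`es maps, and for $k\ge3$ they need not be postcritically finite.

\subsection{Main result}

The maps above are semi-conjugate to Latt\`es maps of lower dimension. This suggests the following notion.

\begin{dfn}
An abelian variety $\TT$ of positive dimension is a \emph{Latt\`es factor} of $f$ if there are a finite group $\Gamma$ of affine automorphisms of $\TT$, an affine map $\mathcal L$ of $\TT$ commuting with $\Gamma$, and a dominant rational map $\psi:\PP^k\dashrightarrow\TT/\Gamma$ which semi-conjugates an iterate of $f$ to the map induced by $\mathcal L$.
\end{dfn}

The \emph{spectrum} of $f$ is the list, for each $n$, of the eigenvalues of $Df^n$ at the fixed points of $f^n$, counted with multiplicity. A family with constant spectrum is \emph{isospectral}.

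\begin{thmA}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be a non-isotrivial algebraic family of holomorphic maps of $\PP^k$ which is stable or isospectral. After replacing $\Lambda$ by a finite cover of a Zariski open subset, the maps $f_\lambda$ have Latt\`es factors $\TT_\lambda$ which depend algebraically on $\lambda$ and are not all isomorphic.
\end{thmA}

In dimension two this leads to a classification.

\begin{thmB}
Let $(f_\lambda)$ be a non-isotrivial algebraic family of holomorphic maps of $\PP^2$ which is stable or isospectral. Then one of the following holds:
\begin{enumerate}
\item every $f_\lambda$ is a Latt\`es map;
\item every $f_\lambda$ is conjugate to the suspension $[P(x,y):Q(x,y):z^d]$ of a Latt\`es map $[P:Q]$ of $\PP^1$.
\end{enumerate}
Conversely, families of these two types are stable.
\end{thmB}

Both theorems come from a statement about a single map.

\begin{thmC}
Let $f\in\Hol_d$ and let $\FF\subset\C$ be an algebraically closed field. Suppose that the eigenvalues of the repelling cycles in $J^*$ belong to $\FF$, and that every Latt\`es factor of $f$ is isomorphic to an abelian variety defined over $\FF$. Then $f$ is conjugate to a map with coefficients in $\FF$.
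\end{thmC}

The \emph{exceptional set} $\mathcal E$ of $f$ is its largest totally invariant proper algebraic subset. It is empty for generic $f$.

\begin{cor}
\begin{enumerate}
\item If one member of a stable or isospectral algebraic family has empty exceptional set, the family is isotrivial or consists of Latt\`es maps. In particular, only finitely many classes of non-Latt\`es maps with $\mathcal E=\emptyset$ have a given spectrum.
\item The image in $\mathcal M_d$ of a stable or isospectral algebraic family has dimension at most $k(k+1)/2$, whatever the degree.
\item A postcritically finite map of $\PP^k$ without Latt\`es factor is conjugate to a map with algebraic coefficients.
\end{enumerate}
\end{cor}

The last item extends the algebraic form of Thurston's rigidity theorem to all dimensions. For $k\ge3$, Theorem A is a necessary condition and not a list of families. We also do not study the subvarieties on which only the higher powers of $\dd\dd^cL$ vanish, which are part of the question in \cite{GTV}.

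\subsection{Outline of proof}

Suppose that the eigenvalues of $f$ lie in $\FF$ but that $f$ cannot be defined over $\FF$. A derivation of $\C$ over $\FF$ gives an infinitesimal deformation of $f$ which does not change the eigenvalues, as in Buium's approach to fields of definition \cite{Bu}. The velocities of the periodic points do not form a rational vector field. The directions in which they fail to do so generate a non-zero invariant algebraic foliation $\F$.

We first study $\F$ near a repelling point. Homoclinic cycles show that the Jacobians along $\F$ of the inverse branches, suitably normalized, are constant on the leaves. This step is inspired by \cite{JX1} and by the matching functions of Gogolev and Rodriguez Hertz \cite{GRH}. It follows that the branches of $f^{-n}\circ f^n$ extend along the leaves. A rescaling argument then shows that they act by constant unitary matrices on the least expanded quotient of $\F$. A rationality principle (Proposition \ref{rat}) makes these local structures global. It adapts the use of Siu's theorem by Dujardin, Favre and Gauthier \cite{DFG}. A growth estimate, modelled on the theory of expanding maps \cite{Gr}, leads to the finiteness of the unitary monodromy. On a finite cover $Y$ of $\PP^k$ we thus get a lift $g$ of $f$ and a vector-valued form $\theta$ along $\F$ with $g^*\theta=A\theta$ for a constant matrix $A$.

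We then create the torus. The deformation defines a non-zero class of Kodaira--Spencer type on which $g^*$ acts by $A$. This class is only defined in codimension one, but we extend it to a resolution of $Y$ (Proposition \ref{polar}). Hence the eigenvalues of $A$ have modulus $\sqrt d$. At this rate, averaging over preimages extends $\theta$ to a global holomorphic $1$-form. The Albanese variety of the resolution is the required factor.

Sections 2 and 3 contain general tools. The foliation is studied in section 4, and the holomorphic forms are built in section 5. The theorems are deduced in section 6.

\section{Inverse branches and rationality}

\subsection{Background}

We write $X=\PP^k$, and $\omega$ is the Fubini--Study form of mass one. Let $\tilde f$ be a homogeneous lift of $f$ and $G=\lim d^{-n}\log\|\tilde f^n\|$. The convergence is uniform on $\C^{k+1}\setminus\{0\}$, and $G=\log\|\cdot\|+O(1)$. The Green current $T$ has potential $G$, satisfies $f^*T=d\cdot T$, and $\mu=T^k$. We use the following facts. The first three are due to Forn\ae ss--Sibony, Briend--Duval and Dinh--Sibony, see \cite[sections 1.3 and 1.4]{DS}.
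\begin{itemize}
\item[(F1)] Quasi-plurisubharmonic functions are $\mu$-integrable, and $\mu$ gives no mass to pluripolar sets. The set $J^*$ is totally invariant, and the repelling cycles it contains are dense in it.
\item[(F2)] For $x\notin\mathcal E$, the measures $d^{-kn}f^{n*}\delta_x$ converge to $\mu$.
\item[(F3)] Every point outside some proper algebraic set $\Sigma$ is the center of a ball on which each $f^n$ has at least $\frac23d^{kn}$ holomorphic inverse branches.
\item[(F4)] The map $f$ is Latt\`es if and only if $\mu$ is absolutely continuous, if and only if $L(f)=\frac k2\log d$ (\cite{BD}). Since $L$ is continuous (\cite{DS}), Latt\`es maps form a closed set.
\end{itemize}
The next lemma follows an argument of Ueda \cite{Ue}, see also \cite{DFG}.

\begin{lem}\label{normal}
Fix a ball in $\C^s$ and $c>0$. The holomorphic maps $\phi$ from this ball to $X$ such that $\phi^*T=\dd\dd^cu$ with $|u|\le c$ have uniformly bounded derivatives on compact subsets.
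\end{lem}

\begin{proof}
Lift $\phi$ to a map $H$ with values in $\C^{k+1}\setminus\{0\}$. As $G\circ H-u$ is pluriharmonic, we can multiply $H$ by a non-vanishing holomorphic function to get $G\circ H=u$. Then $\log\|H\|$ is uniformly bounded, and we apply Cauchy's estimates.
\end{proof}

\subsection{An IFS at a repelling point}\label{ifs}

Let $p\in J^*\setminus(\mathcal E\cup\Sigma)$ be a repelling fixed point, $\tau_0$ the inverse branch of $f$ fixing $p$, and $B_0$ a small ball given by (F3). Choose local coordinates at $p$ in which $\tau_0$ is a strict Euclidean contraction. Let $B\Subset B_0\setminus\mathcal E$ be a ball centered at $p$ in these coordinates, relatively compact in an affine chart. We denote by $\mathcal S_n$ the set of inverse branches $\tau:B\to B$ of $f^n$. Their union $\mathcal S$ is a semigroup. Put $\mathcal Q=\{\tau(p):\tau\in\mathcal S\}$.

\begin{lem}\label{many}
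For every continuous $\chi\ge0$ with compact support in $B$,
\[
\liminf_{n\to\infty}\ \inf_B\ d^{-kn}\sum_{\tau\in\mathcal S_n}\chi\circ\tau\ \ge\ \frac23\int\chi\,\dd\mu .
\]
In particular, a holomorphic function on $B$ which vanishes on $\mathcal Q$ is zero.
\end{lem}

\begin{proof}
Let $I_n$ be the set of all inverse branches of $f^n$ on $B_0$, and $\nu_n=d^{-kn}\sum_{\tau\in I_n}\delta_{\tau(p)}$. We have $\nu_{n+m}\le d^{-km}f^{m*}\nu_n$. So the masses $\kappa_n$ of the $\nu_n$ decrease to some $\kappa\ge2/3$. By (F2), every limit of $(\nu_n)$ is bounded by $\kappa_n\mu$ for all $n$. Hence $\nu_n\to\kappa\mu$.

Since $\tau^*T=d^{-n}T$ for $\tau\in I_n$, the family $\bigcup I_n$ is normal by Lemma \ref{normal}. Thus $\int_{B_0}\tau^*\omega\wedge\omega^{k-1}\ge c(\varepsilon)>0$ whenever $\tau(B)$ has diameter at least $\varepsilon$. The sum of these integrals over $I_n$ is at most $d^{(k-1)n}$, the mass of $f^n_*\omega$. So $\tau(B)$ has diameter less than $\varepsilon$ for all but $o(d^{kn})$ branches, and the inequality follows. It implies that the closure of $\mathcal Q$ contains $J^*\cap B$, which is not pluripolar.
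\end{proof}

\subsection{Rationality principle}

Let $M\in\mathrm{GL}_N(\C(X))$ and $M_n=(M\circ f^{n-1})\cdots(M\circ f)M$.

\begin{pr}[Rationality principle]\label{rat}
Let $[\Phi]:B\dashrightarrow\PP^{N-1}$ be a meromorphic map such that $[M_n\Phi]\circ\tau=[\Phi]$ for all $n$ and all $\tau\in\mathcal S_n$. Then $[\Phi]$ is the restriction of a rational map.
\end{pr}

\begin{proof}
Clearing denominators, we assume that $\Phi$ is holomorphic and that the entries of $M$ are homogeneous polynomials of the same degree. View $B$ in an affine hyperplane of $\C^{k+1}$ and put $\Psi_n=(M\circ\tilde f^{n-1})\cdots M\Phi$. On compact subsets of $B$ we have $\log\|\Psi_n\|\le Cd^n$. The function $u=\log|\det M|-\deg(\det M)\log\|\cdot\|$ on $X$ is $\mu$-integrable. By Birkhoff's theorem there is $x\in B$ with $\Phi(x)\ne0$ and $u(f^nx)=O(n)$, all these values being finite. Cramer's rule gives $\log\|\Psi_n(x)\|\ge-Cd^n$.

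Along a subsequence, the largest coordinate of $\Psi_n(x)$ has a fixed index $i$. Given another index $l$, put $\phi_n=\Psi_{n,l}/\Psi_{n,i}$ and $\phi=\Phi_l/\Phi_i$, so that $\phi_n\circ\tau=\phi$ for $\tau\in\mathcal S_n$. We must show that $\phi$ is rational. The plurisubharmonic functions $d^{-n}\log\|(\Psi_{n,i},\Psi_{n,l})\|$ are locally bounded above and bounded below at $x$, hence bounded in $L^1_{\rm loc}(B)$.

Let $F_n=(f^n,\phi_n):B\dashrightarrow X\times\PP^1$, and let $\varpi=\omega+\omega_{\PP^1}$. We have $\omega_{\PP^1}^2=0$, and the forms $d^{-n}f^{n*}\omega$ have uniformly bounded potentials. The Chern--Levine--Nirenberg inequality therefore gives, for compact $B'\subset B$,
\[
\int_{B'}F_n^*\varpi^j\wedge\omega^{k-j}=O(d^{jn}),\qquad 0\le j\le k .
\]
Take a smooth $\chi\ge0$ with compact support in $B$ and $\int\chi\,\dd\mu=1$. Consider the positive currents $S_n=d^{-kn}F_{n*}(\chi[B])$, defined by integration on the graph of $F_n$. The estimate for $j=k$ bounds their masses. The estimates for $j=k-1$ and $j=k$, together with the Cauchy--Schwarz inequality, give $\dd S_n=O(d^{-n/2})$. So a subsequence converges to a positive closed $(1,1)$-current $S$, and $\int S\wedge\omega^k=\int\chi\,\dd\mu=1$.

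The sets $\tau(B)$, $\tau\in\mathcal S_n$, are disjoint. By Lemma \ref{many}, $S\ge\frac23[\mathrm{graph}\,\phi]$ over $B$. By Siu's theorem, this graph lies in an irreducible algebraic hypersurface $Z$ with $S\ge\frac23[Z]$. The degree of $Z\to X$ is then at most $3/2$, so it is $1$ and $\phi$ is rational.
\end{proof}

We will apply this to fields of subspaces, through Pl\"ucker coordinates. We will also apply it to tensors and connection forms $\Theta$, on which $f$ acts by invertible affine maps with rational coefficients, by taking $\Phi=(\Theta,1)$. In each case a meromorphic object on $B$ which is $\mathcal S$-invariant is rational. Being $\tau_0$-invariant, it is then $f$-invariant.

\section{Properties of finite lifts}

\subsection{Definitions}

\begin{df}
A \emph{lift} of $f$ is a normal irreducible projective variety $Y$, with a finite surjective morphism $\pi:Y\to X$ and a morphism $g:Y\to Y$ such that $\pi\circ g=f\circ\pi$. It is a \emph{Galois lift} if $\pi$ is Galois and $g$ commutes with its Galois group.
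\end{df}

A rational map $g$ with $\pi\circ g=f\circ\pi$ is automatically a finite morphism, because $Y$ is the normalization of $X$ in $K=\C(Y)$. It has degree $d^k$. The fiber of $\pi$ over a periodic point contains a periodic point, so by (F1) the repelling periodic points of $g$ at which $\pi$ is \'etale are Zariski dense.

We fix a projective resolution $\tilde Y\to Y$ which is an isomorphism over the smooth locus. For a prime divisor $D$ of $Y$, we write $\OO_D\subset K$ for its local ring and $e(D)$ for the ramification index of $g$ along $D$. The following properties are standard, and item 2 is Serre's argument \cite{Se}.

\begin{lem}\label{lift}
\begin{enumerate}
\item An effective Weil divisor $\Delta$ with $g^*\Delta\le\Delta$ is zero.
\item The operator $d^{-1/2}g^*$ preserves a Hermitian norm on $H^0(\tilde Y,\Omega^1)$.
\item The Albanese map $a:\tilde Y\to\mathrm{Alb}(\tilde Y)$ is onto, and semi-conjugates $g$ to an expanding affine map $\mathcal L$.
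\item Let $Y^0\subset Y$ be smooth and Zariski open. If $b\in H^1(Y^0,\Z)$ satisfies $g^*b=b$ on $Y^0\cap g^{-1}(Y^0)$, then $b=0$.
\end{enumerate}
\end{lem}

\begin{proof}
1. With respect to $\pi^*\OO(1)$ we have $\deg g^*\Delta=d\deg\Delta$.

2. Take $\|\eta\|^2=\int i\eta\wedge\bar\eta\wedge\pi^*\omega^{k-1}$. As $f^*\omega$ is cohomologous to $d\cdot\omega$, we get $d^{k-1}\|g^*\eta\|^2=d^k\|\eta\|^2$.

3. The map $\mathcal L$ exists by the universal property, and it is an expanding similarity by item 2. The image of $a$ is invariant and has a smooth periodic point. A germ of submanifold invariant under an expanding similarity is affine. So the image is a translate of a subtorus, and it generates $\mathrm{Alb}(\tilde Y)$.

4. Let $b(D)$ be the value of $b$ on a small loop around $D$. Then $b(D)=e(D)b(g(D))$, so $\sum|b(D)|D$ vanishes by item 1. The residue divisor of $b$ on $\tilde Y$ is therefore exceptional. It is also cohomologous to zero, so it vanishes by the negativity lemma. Thus $b\in H^1(\tilde Y,\Z)$. By item 2, all eigenvalues of $g^*$ on this group have modulus $\sqrt d$.
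\end{proof}

\subsection{Invariant polar parts}

Let $\mathcal P=\bigoplus_DK/\OO_D$, the sum being over the prime divisors of $Y$. The quotient $\mathcal P/K$ is the space of polar parts modulo those of rational functions. Polar parts can be pulled back by finite morphisms: $(g^*c)_D=g^*(c_{g(D)})$.

\begin{pr}\label{polar}
Every non-zero eigenvalue of $g^*$ on $\mathcal P/K$ has modulus $\sqrt d$.
\end{pr}

\begin{proof}
On $\tilde Y$ we have $H^1(\tilde Y,\OO)=H^0(\tilde Y,K/\OO)/K$. Taking polar parts along the strict transforms of the divisors of $Y$ gives a map $H^1(\tilde Y,\OO)\to\mathcal P/K$ which commutes with $g^*$. By Lemma \ref{lift} and Hodge symmetry, it suffices to show that an eigenvector with eigenvalue $\sigma\neq0$ lies in its image.

Let $c\in\mathcal P$ represent such a vector, so that $g^{n*}c=\sigma^nc+r_n$ with $r_n\in K$. Choose an effective divisor $S$, pulled back from $X$, which bounds the poles of $c$. Fix a large $n$, and let $q:Y'\to Y$ be the Galois closure of $g^n$, with $Y'$ normal. There are $d^{kn}$ finite morphisms $x_i:Y'\to Y$ with $g^n\circ x_i=q$. Put $u_i=x_i^*r_n$. Then
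\begin{equation}\label{e:poles}
q^*c-u_i=\sigma^nx_i^*c\quad\text{has poles bounded by }x_i^*S .
\end{equation}
Hence $u_i-u_j$ is a global section of the line bundle $\OO_{Y'}(x_i^*S+x_j^*S)$.

Take a resolution $Z$ of $Y'$ on which $q$ induces a morphism $\varphi:Z\to\tilde Y$, and on which $\sum_i\OO_Z(-x_i^*S)=\OO_Z(-\Delta)$ for a divisor $\Delta$. The open sets $Z_i=Z\setminus\mathrm{supp}(x_i^*S-\Delta)$ cover $Z$. Let $R$ be the Jacobian divisor of $\varphi$. We claim that $2\Delta\le R$ if $n$ is large.

Indeed, $g^{n*}S\sim d^nS$, so $S_n=d^{-kn}g^n_*S$ is $\Q$-linearly equivalent to $d^{-n}S$. Its pull-back $\tilde S_n$ to $\tilde Y$ is effective of degree $O(d^{-n})$, so its multiplicity is less than $1/2$ at every point when $n$ is large. The multiplier ideal of $2\tilde S_n$ is then trivial (\cite[Proposition 9.5.13]{La}). By change of variables in the corresponding integral, the coefficients of $R-2\varphi^*\tilde S_n$ are greater than $-1$. Finally $\Delta\le d^{-kn}\sum_ix_i^*S=\varphi^*\tilde S_n$, and $R-2\Delta$ is integral. This proves the claim.

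Thus $(u_i-u_j)$ is a cocycle for the cover $(Z_i)$ with values in $\OO_Z(R)$. The Grauert--Riemenschneider theorem for the generically finite map $\varphi$ gives $R^1\varphi_*\OO_Z(R)=0$ (\cite[Theorem 4.3.9]{La}). So for each affine open $U\subset\tilde Y$ there is a rational function $u_U$ on $Z$ such that $u_U-u_i$ is a section of $\OO_Z(R)$ on $Z_i\cap\varphi^{-1}(U)$ for all $i$. Let $v_U=\mathrm{Tr}_\varphi(u_U)/\deg\varphi\in K$.

If a function has poles bounded by $R$ above the generic point of a divisor, its trace has no pole along this divisor. Therefore $v_U-v_{U'}$ is regular on $U\cap U'$. By (\ref{e:poles}) and $\Delta\le R$, we also get $v_U=c_D$ modulo $\OO_D$ for each $D$ whose strict transform meets $U$. So $(v_U)$ is an element of $H^0(\tilde Y,K/\OO)$ which induces $c$.
\end{proof}

\section{The foliation of an isospectral deformation}

In sections 4 and 5, $\FF\subset\C$ is an algebraically closed field containing the eigenvalues of the repelling cycles in $J^*$, and $f$ is not conjugate to a map defined over $\FF$.

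\subsection{Invariant distributions}

There is a regular function $I$ on $\mathcal M_d$, defined over $\Q$, with $t=I(f)\notin\FF$. Completing $t$ to a transcendence basis, we enlarge $\FF$ so that $\C$ is algebraic over $\FF(t)$ and still $t\notin\FF$. Let $\partial$ be the $\FF$-derivation of $\C$ with $\partial t=1$.

For a lift $Y$ with function field $K$, let $\hat{\mathcal T}_Y$ be the space of $\FF$-derivations of $K$. It has dimension $k+1$ over $K$. We say that $\xi\in\hat{\mathcal T}_Y$ is \emph{vertical} if $\xi(t)=0$ and \emph{horizontal} if $\xi(t)=1$. The vertical derivations are the rational vector fields. Derivations extend uniquely to finite extensions, which defines the pull-backs $g^*\xi$ and $\pi^*\xi$.

Concretely, $\partial$ acts on the coefficients of rational functions on $X$, and $\hat{\mathcal T}_X$ is the space of rational sections of the bundle $\hat TX=\C\partial\oplus TX$. We write $\dd t$ for the first coordinate on this bundle. Differentiating the coefficients of $f$ gives a tangent vector $\partial f\in H^0(X,f^*TX)$ to $\Hol_d$. Put
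\[
\hat Df(c\,\partial+v)=c\,\partial+(c\,\partial f+Df\cdot v).
\]
Then $f^*\xi=(\hat Df)^{-1}(\xi\circ f)$. For a point $x$ with affine coordinates $x_i$, define its \emph{velocity} $\alpha(x)=\partial+\sum(\partial x_i)\,\partial/\partial x_i\in\hat T_xX$. For a rational function $h$, put $\hat\dd h=(\partial h)\dd t+\dd h$. If $h$ is regular at $x$, the chain rule gives
\begin{equation}\label{e:alpha}
\hat Df\cdot\alpha(x)=\alpha(f(x)),\qquad \hat\dd h(\alpha(x))=\partial\big(h(x)\big).
\end{equation}
No regularity of $x\mapsto\alpha(x)$ will be assumed. The next lemma does not use the hypothesis on eigenvalues.

\begin{lem}\label{nohor}
No horizontal $\xi\in\hat{\mathcal T}_X$ satisfies $f^*\xi=\xi$.
\end{lem}

\begin{proof}
Write $\xi=\partial+v$. The equation reads $v\circ f=\partial f+Df\cdot v$. The polar divisor $\Delta$ of $v$ then satisfies $f^*\Delta\le\Delta$, so $v$ is holomorphic. Hence $\partial f$ is tangent to the conjugacy class of $f$, and $1=\partial t=\dd I(\partial f)=0$, which is absurd.
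\end{proof}

\begin{df}
An \emph{invariant distribution} on a lift $Y$ is a $K$-subspace of $\hat{\mathcal T}_Y$ which contains a horizontal element and is stable under $g^{n*}$ for some $n\ge1$.
\end{df}

\begin{lem}\label{min}
There is a smallest invariant distribution $\mathcal D$ on $X$. It is stable under $f^*$ and its vertical part is non-zero. Every invariant distribution on a Galois lift of an iterate of $f$ contains $\pi^*\mathcal D$.
\end{lem}

\begin{proof}
On a Zariski open set where $\pi$ is \'etale, an invariant distribution is a subbundle of $\pi^*\hat TX$ on which $\dd t$ does not vanish. Let $y$ be a repelling periodic point in this set. The fiber at $y$ is invariant under some $\hat Dg^n$, which has the eigenvalue $1$ on it. This eigenvalue is simple on $\hat T_{\pi(y)}X$, so the fiber contains $\alpha(\pi(y))$ by (\ref{e:alpha}). Such points are Zariski dense. Hence the intersection of two invariant distributions is an invariant distribution, and $\mathcal D$ exists.

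The span of $f^*\mathcal D$ is an invariant distribution of the same dimension, so it equals $\mathcal D$. This dimension is at least $2$ by Lemma \ref{nohor}. On a Galois lift, the intersection of the Galois conjugates of an invariant distribution descends to an invariant distribution on $X$, which gives the last assertion.
\end{proof}

Let $\F$ be the algebraic foliation of $X$ generated under Lie brackets by the vertical part of $\mathcal D$, and let $s\ge1$ be its dimension. Put $\hat\F=\mathcal D+\F$. Both $\F$ and $\hat\F$ are stable under $f^*$, and $\F$ is the vertical part of $\hat\F$. We keep the same letters for their pull-backs to lifts.

\subsection{The Jacobian along the leaves}

By (F1) there is a repelling periodic point $p\in J^*\setminus(\mathcal E\cup\Sigma)$ at which $\F$ is regular. We replace $f$ by an iterate which fixes $p$. In subsection \ref{ifs} we can choose coordinates $(z,w)\in\C^s\times\C^{k-s}$ in which $\F=\{\dd w=0\}$. The balls $B\cap\{w=\mathrm{const}\}$ are called \emph{plaques}. Taking $B$ small, we choose a rational section $\Omega$ of $\det\F^*$ without zero or pole on $\overline B$. Define rational functions $j_n$ by $f^{n*}\Omega=j_n\Omega$.

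\begin{pr}\label{livsic}
There is a rational section $\beta$ of $\F^*$, holomorphic on $B$ and closed along the leaves, such that $f^*\beta=\beta+\dd\log j_1$ on $\F$.
\end{pr}

\begin{proof}
A branch $\tau\in\mathcal S_n$ acts on sections of $\hat T^*X$ through $\hat D\tau=(\hat Df^n)^{-1}$. Let $\mathcal N$ be the module of holomorphic sections of $\hat T^*X$ over $B$ which vanish on $\alpha(q)$ for all $q\in\mathcal Q$. By (\ref{e:alpha}), $\tau^*\mathcal N\subset\mathcal N$. So the span of $\mathcal N$ over the meromorphic functions is $\mathcal S$-invariant, and it is rational by Proposition \ref{rat}. It does not contain $\dd t$, by the last assertion of Lemma \ref{many}. Its annihilator is thus an invariant distribution. Therefore \emph{every element of $\mathcal N$ vanishes on $\mathcal D$}.

For $\tau\in\mathcal S_n$, the section $\beta_\tau=\tau^*\hat\dd\log j_n$ is holomorphic on $B$, and $\beta_{\tau\circ\tau'}=\tau'^*\beta_\tau+\beta_{\tau'}$. If $\tau(B)\Subset B$, then $\tau$ has an attracting fixed point $x=\lim\tau^i(p)$, which lies in $J^*$. The number $j_n(x)$ is a product of eigenvalues of $D_xf^n$, so it lies in $\FF$. By (\ref{e:alpha}),
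\begin{equation}\label{e:per}
\beta_\tau(\alpha(x))=0 .
\end{equation}
On the hyperplanes $\{\dd t=1\}$, the maps $\hat D_x\tau_0$ are affine contractions, and for $x=p$ the fixed vector is $\alpha(p)$. Hence $\hat D\tau_0^m$ converges exponentially fast, uniformly on $B$, to $\xi\mapsto\dd t(\xi)\alpha(p)$. Since $\beta_{\tau_0}(\alpha(p))=0$, the series
\[
\beta=\sum_{i\ge0}\tau_0^{i*}\beta_{\tau_0}=\lim_{m\to\infty}\beta_{\tau_0^m}
\]
converges, and $\beta(\alpha(p))=0$. Put $\gamma_\tau=\tau^*\beta+\beta_\tau-\beta$.

Let $x_m$ be the fixed point of $\tau_0^m\circ\tau$. Then $x_m\to p$. Moreover $\alpha(x_m)\to\alpha(p)$, because $\alpha(x_m)$ is the fixed vector of $\hat D_{x_m}(\tau_0^m\circ\tau)$ in $\{\dd t=1\}$. Applying (\ref{e:per}) to $\tau_0^m\circ\tau$ and letting $m\to\infty$, we get $\gamma_\tau(\alpha(p))=0$ for every $\tau\in\mathcal S$. The relation $\gamma_{\tau\circ\tau'}=\tau'^*\gamma_\tau+\gamma_{\tau'}$ now gives $\gamma_\tau(\alpha(\tau'(p)))=0$. So $\gamma_\tau\in\mathcal N$, and $\gamma_\tau$ vanishes on $\mathcal D$.

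The restrictions of $\beta$ and $\gamma_\tau$ to $TX$ are closed $1$-forms. Hence $\gamma_\tau$ vanishes on the foliation $\F$ generated by the vertical part of $\mathcal D$. In other words, $\beta=\tau^*(\beta+\dd\log j_n)$ on $\F$ for all $\tau\in\mathcal S_n$. We conclude by applying Proposition \ref{rat} to $\beta|_\F$.
\end{proof}

\subsection{Continuation along the plaques}

We call \emph{symmetry of order $n$} a local biholomorphism $h$ of $X$ with $f^n\circ h=f^n$. It preserves $\F$ and $T$.

\begin{pr}\label{extend}
For every $n$ there is a proper algebraic set $\Sigma_n$ with the following property. If $h$ is a germ of symmetry of order $n$ at $x\in B\setminus\Sigma_n$, its restriction to the plaque of $x$ extends to a holomorphic map from the whole plaque to $X$.
\end{pr}

\begin{proof}
Call a prime divisor \emph{transverse} if it is not invariant by the foliation $\F$. This property is preserved by images and preimages under $f$. Let $D$ be transverse, and let $D'$ be a prime divisor meeting $B$ with $f^n(D')=D$. We claim that the ramification index $e'$ of $f^n$ along $D'$ depends only on $D$, and not on $(n,D')$.

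On a leaf, the multivalued volume form $\Omega'=\exp(-\int\beta)\,\Omega$ is defined up to a constant, and it is $f$-invariant up to constants by Proposition \ref{livsic}. It is holomorphic and non-zero at a generic point of $D'$, because $D'$ meets $B$. Between the leaf of this point and the leaf of its image, $f^n$ has the form $(u,y_2,\dots,y_s)\mapsto(u^{e'},y_2,\dots,y_s)$. So at a generic point of $D=\{y_1=0\}$, the form $\Omega'$ is comparable on the leaf to $y_1^{1/e'-1}\dd y_1\wedge\dots\wedge\dd y_s$. This determines $e'$ and proves the claim.

Now let $D''$ be any component of $f^{-n}(D)$, with ramification index $e''$. It is not contained in $\mathcal E$, since $\mathcal E$ is totally invariant and disjoint from $B$. By (F2), a component of some $f^{-m}(D'')$ meets $B$. By the claim, $f^{n+m}$ has index $e'$ along this component. Hence $e''$ divides $e'$.

Let $W$ be the normalization of $\{(x,y)\in X^2:f^n(x)=f^n(y)\}$, and let $\Sigma_n$ be the branch locus of the first projection $W\to X$. By purity it is a hypersurface, possibly empty. The ramification indices of $W$ over $D'$ are the numbers $e''/\gcd(e',e'')=1$. So no transverse component of $\Sigma_n$ meets $B$, and $\Sigma_n\cap B$ is a union of plaques. Over any other plaque, $W$ is a trivial covering. The germ $h$ is a local section of this covering, so it extends.
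\end{proof}

\subsection{The slow form}

Let $\rho>1$ be the smallest modulus of an eigenvalue of $D_pf$ on $\F_p=\C^s$. Write $\C^s=V\oplus V'$ and $D_pf|_{\F_p}=A\oplus A'$, where the eigenvalues of $A$ have modulus $\rho$ and those of $A'$ have larger modulus. Let $\theta_0:\C^s\to V$ be the projection. We identify $\F_x$ with $\C^s$ for $x\in B$.

\begin{lem}
There are $\rho_1>\rho$ and a holomorphic form $\theta:\F|_B\to V$, closed along the plaques and equal to $\theta_0$ at $p$, such that $\tau_0^*\theta=A^{-1}\theta$ and
\begin{equation}\label{e:slow}
D\tau_0^n|_\F=A^{-n}\theta+O(\rho_1^{-n}).
\end{equation}
\end{lem}

\begin{proof}
Put $P_n=D\tau_0^n|_\F$. For some $r<1$ we have $P_{n+1}=(A\oplus A')^{-1}P_n+E_n$ with $E_n=O(r^n\|P_n\|)$. It follows that $\|P_n\|=O((\rho-\varepsilon)^{-n})$ for all small $\varepsilon>0$. So $E_n=O(\rho_1^{-n})$ for some $\rho_1>\rho$, which we take smaller than the moduli of the eigenvalues of $A'$. The $V'$-component of $P_n$ is then $O(\rho_1^{-n})$. The form
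\[
\theta=\lim A^n\theta_0P_n=\theta_0+\sum_{i\ge0}A^{i+1}\theta_0E_i
\]
has the required properties.
\end{proof}

We shrink $B$ so that $\theta$ is onto at every point.

\begin{pr}\label{unitary}
There is a compact group $\mathbb U\subset\mathrm{GL}(V)$ with the following property. If $\tau$ is an inverse branch of $f^n$ from a connected open subset of $B$ into $B$, then $A^n\tau^*\theta=C_\tau\theta$ for a constant $C_\tau\in\mathbb U$.
\end{pr}

\begin{proof}
\emph{Step 1: the group.} Let $\Pi$ be the plaque of $p$. Let $\mathcal K$ be the set of germs $\phi:(\Pi,p)\to(\Pi,p)$ whose conjugates $\phi_j=\tau_0^j\circ\phi\circ\tau_0^{-j}$, $j\ge0$, extend to a common neighborhood of $p$ in $\Pi$, with values in $\Pi$ and with $\phi_j^*T=T$. By Cauchy's estimates, $\mathcal K$ is a semigroup. For $j$ large, the formula $\phi=f^j\circ\phi_j\circ\tau_0^j$ extends $\phi$ to a map $\Pi\to X$ with $\phi^*T=T$. By Lemma \ref{normal}, $D_p\phi$ is bounded uniformly in $\phi\in\mathcal K$.

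If $N:V'\to V$ is the off-diagonal block of $D_p\phi$, that of $D_p\phi_j$ is $A^{-j}NA'^j$. It is bounded, so $N=0$. The matrices $\theta_0D_p\phi|_V$ therefore form a bounded semigroup $\mathcal C$, with $A^{-1}\mathcal CA\subset\mathcal C$. Let $\mathbb U$ be the closure of the group of units of $\mathcal C$. It is a compact Lie group with $A^{-1}\mathbb UA\subset\mathbb U$. Comparing dimensions and numbers of components, we see that $A$ normalizes $\mathbb U$.

\emph{Step 2: rescaling.} Let $h$ be a symmetry of order $n$ between connected open subsets of $B$. Choose $x$ in its domain such that $x_m=\tau_0^m(x)$ and $\tau_0^m(h(x))$ avoid $\Sigma_{n+m}$ for all $m$. Such points are dense. The germ $h_m=\tau_0^m\circ h\circ f^m$ at $x_m$ is a symmetry of order $n+m$. By Proposition \ref{extend} it extends to the plaque of $x_m$. The extension still satisfies $f^{n+m}\circ h_m=f^{n+m}$, hence $h_m^*T=T$.

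We regard these extensions as functions of $z$. Both $x_m$ and $h_m(x_m)$ tend to $p$. By Lemma \ref{normal}, for large $m$ the maps $h_m$ send a fixed neighborhood of $z=0$ into plaques of $\frac12B$, with bounded derivatives. On this neighborhood $h_{m+1}\circ\tau_0=\tau_0\circ h_m$. By a diagonal extraction and the continuity of the potentials of $T$, every limit of $(h_m)$ belongs to $\mathcal K$. So the sequence $C_m=\theta_0D_{x_m}h_m|_V$ is bounded and its limit points lie in $\mathcal C$.

\emph{Step 3: conclusion.} Differentiate $h_m\circ\tau_0^m=\tau_0^m\circ h$ along $\F$ at $x$, use (\ref{e:slow}) and project to $V$. This gives
\[
C_mA^{-m}\theta_x=A^{-m}(h^*\theta)_x+O(\rho_1^{-m}).
\]
As $\|A^m\|\rho_1^{-m}\to0$, the form $(h^*\theta)_x$ vanishes on $\ker\theta_x$. Thus $(h^*\theta)_x=C\theta_x$ for some matrix $C$, and $C_m=A^{-m}CA^m+o(1)$.

The eigenvalues of conjugation by $A$ have modulus one. A bounded orbit of this operator lies in the sum of its eigenspaces, so it is recurrent. Hence $C$ is a limit point of $(C_m)$ and $C\in\mathcal C$. The same argument applied to $h^{-1}$ gives $C\in\mathbb U$. By continuity, $h^*\theta=C(x)\theta$ on the whole domain of $h$, where $C(x)$ is holomorphic with values in $\mathbb U$. A holomorphic map into a unitary group is constant. Finally, take $h=\tau\circ\tau_0^{-n}$. We obtain $A^n\tau^*\theta=A^nCA^{-n}\theta$, and $A^nCA^{-n}\in\mathbb U$.
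\end{proof}

\subsection{Finiteness of the monodromy}

By Propositions \ref{unitary} and \ref{rat}, $\F'=\ker\theta$ is rational and $f$-invariant. It is a foliation, because $\theta$ is closed along the plaques, and $\F'\ne\F$. The flat connection on $\F/\F'$ over $B$ for which $\theta$ is parallel is also $\mathcal S$-invariant, hence rational. So $\theta$ can be continued analytically along all paths in a Zariski open set $X^0\supset B$.

Continuation along a loop $\gamma$ based at $p$ changes $\theta$ into $\mon(\gamma)\theta$. Let $\Gamma\subset\mathrm{GL}(V)$ be the group of these matrices. Every loop is homotopic to a loop $\gamma$ in $X^0\cap f^{-1}(X^0)$. Continuing the identity $f^*\theta=A\theta$ along it, we find
\begin{equation}\label{e:mon}
\mon(f\circ\gamma)=A\,\mon(\gamma)A^{-1}.
\end{equation}
For $\tau\in\mathcal S_n$, continue $f^{n*}\theta=A^n\theta$ along a path $c$ from $p$ to $\tau(p)$ in $B\cap f^{-n}(X^0)$. This gives $C_\tau=\mon(f^n\circ c)\in\Gamma$.

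\begin{lem}\label{growth}
The group $\Gamma$ is contained in $\mathbb U$ and has polynomial growth.
\end{lem}

\begin{proof}
Choose a finite symmetric set of smooth loops $\gamma_i$ generating $\pi_1(X^0,p)$. For $u\in\mathrm{PU}(k+1)$ close to the identity, the loops $u\gamma_i$ are based in $B$ and have the same monodromies. For almost every $u$ they avoid the critical values of all iterates. Let $\ell_n(u)$ be the total length of their lifts by $f^n$. Summing over the local inverse branches of $f^n$, we have
\[
\int\ell_n(u)\,\dd u\le C\int_X\sum_\tau\|D\tau\|\,\omega^k\le C'd^{kn/2}\Big(\int_Xf^n_*\omega\wedge\omega^{k-1}\Big)^{1/2}=C'd^{kn-n/2}.
\]
So we can fix such a $u$ with $\ell_n(u)=O(d^{kn-n/3})$.

A word of length at most $R$ in the loops $u\gamma_i$ has $d^{kn}$ lifts, of total length $O(Rd^{kn-n/3})$. By (F2), a proportion bounded below of these lifts start in $\frac12B$ when $n$ is large. Let $n$ be the least integer with $d^{n/3}\ge C''R$, where $C''$ is a large constant. Then one of the lifts stays in $B$. If $\tau$ and $\tau'$ are the inverse branches at $u(p)$ given by its endpoints, continuation along the word changes $A^n\tau^*\theta$ into $A^n\tau'^*\theta$. Its monodromy is thus $C_\tau^{-1}C_{\tau'}\in\mathbb U$. There are at most $d^{2kn}=O(R^{6k})$ such matrices.
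\end{proof}

\begin{pr}\label{cover}
After replacing $f$ by an iterate, there is a Galois lift $(Y,\pi,g)$, \'etale over $B$, on which $\theta$ extends to a rational form along $\F$ with $g^*\theta=A\theta$.
\end{pr}

\begin{proof}
By Gromov's theorem \cite{Gr}, $\Gamma$ is virtually nilpotent. The identity component $\mathbb U_0$ of its closure is compact and nilpotent, so it is a compact torus. By (\ref{e:mon}), $A$ normalizes $\mathbb U_0$ and so permutes its weights on $V$. Passing to an iterate, we assume that $A$ centralizes $\mathbb U_0$.

Let $\Gamma_0=\Gamma\cap\mathbb U_0$. Let $Y^0\to X^0$ be the finite Galois covering associated with $\mon^{-1}(\Gamma_0)$, and $Y$ the normalization of $X$ in its function field. By (\ref{e:mon}), $f$ lifts to a map $g$ of $Y$ fixing the base point, and the surjection $\mon:H_1(Y^0,\Z)\to\Gamma_0$ is $g$-invariant. By item 4 of Lemma \ref{lift}, the finitely generated abelian group $\Gamma_0$ has no non-zero homomorphism to $\Z$. So it is finite. Then $\Gamma$ is finite, $\mathbb U_0$ and $\Gamma_0$ are trivial, and $\theta$ is single-valued on $Y^0$, with $g^*\theta=A\theta$. After a further iteration $A$ centralizes $\Gamma$, so that $g$ commutes with the Galois group $\Gamma$.

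The tensors $\Theta_j=\sum_{C\in\Gamma}(C\theta)^{\otimes j}$ satisfy $(A^{\otimes j})^n\tau^*\Theta_j=\Theta_j$ for $\tau\in\mathcal S_n$, since $C_\tau\in\Gamma$. They are rational by Proposition \ref{rat}. By Newton's identities, the coefficients of $\theta$ in a rational frame are algebraic functions. Being single-valued on $Y^0$, they are rational on $Y$.
\end{proof}

\section{Creating a Latt\`es factor}

We work on the lift $Y$ of Proposition \ref{cover}, with $K=\C(Y)$. The map $\theta:\F\to K\otimes V$ is onto, with kernel $\F'$, and $g^*(\theta(v))=A\theta(g^*v)$ for $v\in\F$. We fix a horizontal element $\xi\in\hat\F$.

\subsection{The slow rate of expansion}

\begin{lem}\label{local}
There are horizontal elements $\xi_D\in\hat\F$, indexed by the prime divisors of $Y$, such that $\theta(\xi_D-g^*\xi_{g(D)})$ has no pole along $D$ for every $D$, and $\theta(\xi-\xi_D)$ has no pole along $D$ for all but finitely many $D$.
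\end{lem}

\begin{proof}
Let $N_D$ be the set of $\zeta\in\hat\F$ which preserve $\OO_D$, and $N_D^{\log}$ the set of those which also preserve its maximal ideal $\mathfrak m_D$. Then $\mathfrak m_DN_D\subset N_D^{\log}\subset N_D$. Take a non-zero $y\in\mathfrak m_D$, and $y_2,\dots,y_k\in\OO_D$ inducing a transcendence basis of $\C(D)$ over $\C$. An element $\zeta\in\hat\F$ lies in $N_D^{\log}$ if and only if $\zeta(t)$, $\zeta(y)/y$ and the $\zeta(y_i)$ lie in $\OO_D$. If $y$ is a uniformizer, it lies in $N_D$ if and only if $\zeta(t)$, $\zeta(y)$ and the $\zeta(y_i)$ lie in $\OO_D$. So these sets are lattices, and
\[
N_D^{\log}=\OO_D\,g^*N_{g(D)}^{\log}\ \text{ for all }D,\qquad N_D=\OO_D\,g^*N_{g(D)}\ \text{ if }e(D)=1 .
\]
The same relations hold for their intersections with $\F$.

Call $D$ \emph{good} if $N_D$ contains a horizontal element and $\theta(N_D\cap\F)\subset\OO_D\otimes V$. All but finitely many $D$ are good and satisfy $\xi\in N_D$. We apply item 1 of Lemma \ref{lift} three times.

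First, let $b(D)\ge0$ be the largest order of a pole along $D$ in $\theta(N_D^{\log}\cap\F)$. It vanishes for good $D$, and $b(D)=e(D)b(g(D))$. Hence $b=0$.

Second, let $m(D)\ge0$ be the smallest order of $\zeta(t)$ along $D$, for $\zeta\in N_D^{\log}$. We have $m(D)=e(D)m(g(D))$, and $m(D)\le1$ for good $D$. The divisor $\Delta=\sum_{m(D)\ge2}m(D)D$ satisfies $g^*\Delta\le\Delta$. Hence $m\le1$ everywhere. In particular $m(D)=m(g(D))$, and $e(D)=1$ when $m(D)=1$.

Third, if $m(D)=1$, then $D$ is good if and only if $g(D)$ is good. The sum of the divisors with $m(D)=1$ which are not good is thus $g^*$-invariant, so there are none.

It remains to choose a horizontal $\xi_D$ in $N_D^{\log}$ if $m(D)=0$, and in $N_D$ if $m(D)=1$.
\end{proof}

\begin{pr}\label{rate}
We have $\rho=\sqrt d$.
\end{pr}

\begin{proof}
The polar parts $c_D=\theta(\xi-\xi_D)$ define an element $c\in\mathcal P\otimes V$. By Lemma \ref{local},
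\[
g^*c=Ac+Ar,\qquad\text{where } r=\theta(g^*\xi-\xi)\in K\otimes V .
\]
Suppose that the class of $c$ in $(\mathcal P/K)\otimes V$ is non-zero. Its coordinates then span a non-zero invariant subspace of $\mathcal P/K$, on which the eigenvalues of $g^*$ are eigenvalues of $A$. Proposition \ref{polar} gives $\rho=\sqrt d$.

Otherwise, adding an element of $\F$ to $\xi$, we can assume $c=0$. Then $r$ has no poles, so it is constant. Adding to $\xi$ an element $v\in\F$ with $\theta(v)$ constant changes $r$ by $(A^{-1}-\mathrm{Id})\theta(v)$. So we can assume $r=0$. Now $K\xi+\F'$ is an invariant distribution. By Lemma \ref{min}, the foliation $\F'$ contains the vertical part of $\mathcal D$, hence it contains $\F$. This is a contradiction.
\end{proof}

\subsection{Holomorphic forms}

\begin{pr}\label{form}
There is a $V$-valued holomorphic $1$-form $\eta$ on $\tilde Y$ whose restriction to $\F$ is $\theta$.
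\end{pr}

\begin{proof}
Take a smooth $\chi\ge0$ with compact support in $B$ and $\int\chi\,\dd\mu=1$. Choose a smooth $V$-valued $(1,0)$-form $\vartheta$, compactly supported in $\pi^{-1}(B)$, with $\vartheta|_\F=(\chi\circ\pi)\theta$. Put $\vartheta_n=d^{-kn}g^n_*\vartheta$, where the push-forward to $\tilde Y$ is taken after resolving the indeterminacies of $g^n$. This operation commutes with $\dd$. It sends a smooth form to an integrable form, given almost everywhere by the sum over the local inverse branches $\tau$ of $g^n$.

As $g$ commutes with $\Gamma$, the map $\pi$ sends a generic fiber of $g^n$ bijectively to a fiber of $f^n$. So $g^n_*\pi^*\omega=\pi^*f^n_*\omega$ almost everywhere. The latter current has mass $O(d^{(k-1)n})$ on $\tilde Y$, in view of its cohomology class. Measuring $D\tau$ with a K\"ahler metric of $\tilde Y$ at the source and $\pi^*\omega$ at the target, this means that $\int_{\tilde Y}\sum_\tau\|D\tau\|^2=O(d^{(k-1)n})$. We have $|\tau^*\vartheta|\le C\|D\tau\|$ and $|\tau^*\dd\vartheta|\le C\|D\tau\|^2$. Using the Cauchy--Schwarz inequality for the first estimate, we get
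\[
\|\vartheta_n\|_{L^2(\tilde Y)}=O(d^{-n/2}),\qquad\|\dd\vartheta_n\|_{L^1(\tilde Y)}=O(d^{-n}).
\]
On the other hand $\vartheta_n|_\F=(\chi_n\circ\pi)A^{-n}\theta$, where $\chi_n=d^{-kn}f^n_*\chi$ is bounded and tends to $1$ almost everywhere by (F2). Hence $\|A^{-n}\|=O(d^{-n/2})$. The eigenvalues of $A$ have modulus $\sqrt d$ by Proposition \ref{rate}, so $A$ is diagonalizable and $\|A^n\|=O(d^{n/2})$.

The sequence $A^n\vartheta_n$ is therefore bounded in $L^2$, and its differential tends to $0$ in $L^1$. A weak limit $\eta$ is a closed $(1,0)$-current, hence a holomorphic form, and $\eta|_\F=\theta$.
\end{proof}

\section{Proof of the main result}

\subsection{Arbitrary dimension}

\begin{proof}[Proof of Theorem C]
Suppose that $f$ is not conjugate to a map defined over $\FF$, and apply sections 4 and 5. Enlarging $\FF$ and iterating $f$ preserve the hypotheses of the theorem. Let $a:\tilde Y\to\TT$ be the Albanese map. By Proposition \ref{form}, $a$ is not constant along $\F$. By Lemma \ref{lift}, it is onto and semi-conjugates $g$ to an affine map $\mathcal L$. The group $\Gamma$ acts affinely on $\TT$ and commutes with $\mathcal L$. Passing to the quotient by $\Gamma$, we see that $\TT$ is a Latt\`es factor of $f$.

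Take a fixed point of $\mathcal L$ as origin. By hypothesis $\TT$ comes from an abelian variety $\TT_0$ over $\FF$. Since $\FF$ is algebraically closed, the isogeny $\mathcal L$ is defined over $\FF$ as well. So the field $K_0=a^*\FF(\TT_0)\subset K$ is a finite extension of $g^*K_0$, and $t$ is transcendental over $K_0$. The derivations of $K$ which vanish on $K_0$ thus form an invariant distribution. Its vertical part is the foliation $\ker Da$. By Lemma \ref{min}, $\F\subset\ker Da$, a contradiction.
\end{proof}

From now on, given an algebraic family, $\FF_0$ denotes a countable algebraically closed field over which it is defined. A parameter is \emph{generic} if it lies in no proper subvariety defined over $\FF_0$. Generic parameters are dense in $\Lambda$ and form one orbit of $\mathrm{Aut}(\C/\FF_0)$.

\begin{lem}\label{const}
In a stable or isospectral algebraic family, the eigenvalues of the repelling cycles in $J^*$ belong to $\FF_0$.
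\end{lem}

\begin{proof}
In the stable case these cycles move holomorphically, locally in $\lambda$. Consider the product of the characteristic polynomials of $(D_xf_\lambda^n)^{-1}$, over the repelling fixed points $x\in J^*$ of $f^n_\lambda$. Its coefficients are bounded holomorphic functions on the quasi-projective manifold $\Lambda$, so they are constant. In both cases, each eigenvalue therefore occurs at a parameter in $\Lambda(\FF_0)$, where all periodic points are defined over $\FF_0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\lambda_0$ be generic. Using a transcendence basis of $\C$ over $\FF_0(\lambda_0)$, enlarge $\FF_0$ to an algebraically closed field $\FF$ over which $\lambda_0$ is still generic, and such that $\C$ is algebraic over $\FF(\lambda_0)\simeq\FF(\Lambda)$. The family is not isotrivial, so the class of $f_{\lambda_0}$ is not in $\mathcal M_d(\FF)$. By Lemma \ref{const} and Theorem C, $f_{\lambda_0}$ has a Latt\`es factor $\TT$ which cannot be defined over $\FF$.

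The data $(\TT,\Gamma,\mathcal L,\psi)$ and a polarization of $\TT$ are defined over a finite extension of $\FF(\Lambda)$. They spread out over a finite cover of a Zariski open subset of $\Lambda$. The induced map to the moduli space of polarized abelian varieties is defined over $\FF$, and it is not constant since $\TT$ cannot be defined over $\FF$. As an abelian variety has only countably many polarizations, the $\TT_\lambda$ are not all isomorphic.
\end{proof}

\begin{lem}\label{full}
Let $\TT$ be a Latt\`es factor of $f$, with $\psi$ semi-conjugating $f^N$. If $\dim\TT=k$, then $f$ is a Latt\`es map. If $\dim\TT<k$, the indeterminacy set $I_\psi$ is non-empty and $f^{-N}(I_\psi)\subset I_\psi$.
\end{lem}

\begin{proof}
In the first case, the flat volume form pulls back by $\psi$ to a finite absolutely continuous measure $\nu$ with $f^{N*}\nu=d^{kN}\nu$. It is proportional to $\mu$ by (F2), and (F4) applies. In the second case $I_\psi\ne\emptyset$, because non-constant morphisms from $\PP^k$ are finite. If $\psi$ is holomorphic at $x$, so is $\psi\circ f^N$. As $f^N$ is open, $\psi$ is then bounded in an affine chart near $f^N(x)$, hence holomorphic there.
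\end{proof}

\begin{proof}[Proof of the Corollary]
1. Suppose that the family is not isotrivial. By Theorem C a generic member has a Latt\`es factor, which we transport to all generic parameters by $\mathrm{Aut}(\C/\FF_0)$. If it has dimension $k$, all members are Latt\`es maps by Lemma \ref{full} and (F4). Otherwise the sets $I_\psi$ lie in hypersurfaces of bounded degree. Taking Hausdorff limits, every member $f$ has a non-empty compact set, contained in a hypersurface, which is backward invariant under $f^N$. By (F1) and (F2) this set lies in $\mathcal E$. For the finiteness assertion, apply this to resolutions of the finitely many components of the algebraic set of maps with a given spectrum.

2. Let $f$ be a generic member, with Latt\`es factors $\TT_1,\dots,\TT_l$. Form the fiber product of $X$ and $\prod\TT_i$ over $\prod\TT_i/\Gamma_i$. A periodic component dominating $X$ defines a lift $Y$ of an iterate of $f$ which dominates each $\TT_i$. So the $\TT_i$ are quotients of $\mathrm{Alb}(\tilde Y)$, which has dimension at most $k$ by Lemma \ref{lift}. Consider now the simple abelian varieties occurring in the Latt\`es factors of $f$, one for each isogeny class. Their product has dimension at most $k$. It is thus defined over an algebraically closed field $\FF$ of transcendence degree at most $k(k+1)/2$ over $\FF_0$. All Latt\`es factors of $f$ are then defined over $\FF$, and so is the class of $f$ by Theorem C.

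3. Such a map is a generic member of an algebraic family defined over $\FF_0=\overline\Q$. Let $C$ be the critical divisor in $\Lambda\times X$. The currents $f^n_*[C]$ are supported on a fixed hypersurface whose components dominate $\Lambda$. Computing degrees on a fiber, their multiplicities are $O(d^{(k-1)n})$. This bound on the local masses implies stability (\cite[Proposition 3.12]{BBD}, see \cite[Theorem 1.2]{BJX}). We conclude by Lemma \ref{const} and Theorem C.
\end{proof}

\subsection{Dimension two}

\begin{proof}[Proof of Theorem B]
We have $L=\log d$ for Latt\`es maps and $L=\frac32\log d$ for suspensions of Latt\`es maps (\cite{BJ}). This gives the converse. Both types of maps form closed sets. For the second one, note that along a converging sequence, the restrictions to the invariant lines have a subsequence converging to a Latt\`es map. The limit is conjugate to the suspension of this map, because $\mathcal M_d$ is separated. It therefore suffices to treat a generic member $f$. By Theorem C it has a Latt\`es factor $\TT$ which cannot be defined over $\FF_0$. By Lemma \ref{full} we can assume that $\TT$ is an elliptic curve.

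\emph{Step 1: the pencil.} The Stein factorization of $\psi$ gives a pencil with irreducible generic member, invariant under an iterate $f^N$. Let $h$ be the induced map on its base $\PP^1$, of degree $\delta=d^N$. It has $\TT$ as a Latt\`es factor, so it is a Latt\`es map and has no exceptional point. The flat area forms of $\TT$ and of the torus of $h$ both induce its equilibrium measure $\mu_h$. The algebraic correspondence between these tori is thus locally affine, and they are isogenous. The torus of $h$ is a cover of $\PP^1$ branched over the postcritical set. Hence $h$ is not conjugate to a map defined over $\FF_0$.

Dabija and Jonsson \cite{DJ} proved that an invariant irreducible pencil is either a pencil of lines or a binomial pencil $[x^ay^b:z^{a+b}]$. In a binomial pencil only one member has reducible support, and it would give an exceptional point of $h$. So we have a pencil of lines, and in suitable coordinates
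\[
f^N=[P(x,y):Q(x,y):R(x,y,z)],\qquad R=z^\delta+\sum_{j=2}^\delta a_j(x,y)z^{\delta-j}.
\]
Put $\tilde h=(P,Q)$. Let $\mu_\ell$ be the restriction of $T$ to a line $\ell$ of the pencil. It has no atoms and depends continuously on $\ell$. The probability measure $\int\mu_\ell\,\dd\mu_h(\ell)$ is fixed by $\delta^{-2}f^{N*}$ and gives no mass to curves, so it equals $\mu$ by (F2). Thus $J^*$ contains the support of every $\mu_\ell$.

\emph{Step 2: the $a_j$ vanish.} Let $\zeta\in\C^2\setminus\{0\}$ be periodic for $\tilde h$, of period $n$. The return map on the corresponding line is the monic centered polynomial $R^{(n)}=R(\tilde h^{n-1}\zeta,\cdot)\circ\dots\circ R(\zeta,\cdot)$. By Step 1, its repelling cycles are repelling cycles of $f$ in $J^*$. A polynomial is not a Latt\`es map, so by Theorem C in dimension one, $R^{(n)}$ is conjugate to a map defined over $\FF_0$. Being monic and centered, it lies in $\FF_0[z]$. Now $R(\zeta,\cdot)$ is the polynomial part at infinity of the $\delta^{n-1}$-th root of $R^{(n)}$. Hence $a_j(\zeta)\in\FF_0$.

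Suppose that $a_j\ne0$. The rational function $b=(a_j\circ\tilde h)/a_j^\delta$ on $\PP^1$ is not constant, since $h$ has no exceptional point. Every periodic point of $h$ lifts to a periodic point of $\tilde h$. So the image of $(b,b\circ h)$ contains infinitely many points of $\FF_0^2$, and $b\circ h$ is algebraic over $\FF_0(b)$. Apply the construction of subsection 4.1 to $h$. The horizontal derivation $\xi$ with $\xi(b)=0$ also kills $b\circ h$, so $h^*\xi=\xi$. This contradicts Lemma \ref{nohor}. Therefore $f^N=[P:Q:z^\delta]$.

\emph{Step 3: from $f^N$ to $f$.} A totally invariant curve lies in the critical set of an iterate of $f^N$, which consists of $\{z=0\}$ and lines of the pencil. As $h$ has no exceptional point, the only such curve is $\{z=0\}$. So it is totally invariant under $f$, and $f$ is a polynomial map of $\C^2$. Its escape rate function is $\max(G_h,0)$, where $G_h$ is the homogeneous Green function of $\tilde h$. For $v\ne0$, the polynomial curve $\phi(u)=u^df(v/u)$ therefore satisfies $G_h\circ\phi=d\cdot G_h(v)$ near $u=0$. Since $\mu_h$ has full support, the projection of $\phi$ to $\PP^1$ is constant, and then $\phi$ is constant. Thus $f$ is homogeneous. It is the suspension of a map whose $N$-th iterate is $h$, and this map is Latt\`es by (F4).
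\end{proof}

\begin{thebibliography}{99}
\bibitem{BJ} E. Bedford, M. Jonsson, Dynamics of regular polynomial endomorphisms of $\C^k$, \emph{Amer. J. Math.} 122 (2000).
\bibitem{BBD} F. Berteloot, F. Bianchi, C. Dupont, Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\PP^k$, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).
\bibitem{BB} F. Berteloot, X. Buff, On the stability of holomorphic families of endomorphisms of $\PP^k$, arXiv:2501.07675.
\bibitem{BD} F. Berteloot, C. Dupont, Une caract\'erisation des endomorphismes de Latt\`es par leur mesure de Green, \emph{Comment. Math. Helv.} 80 (2005).
\bibitem{BJX} F. Bianchi, Z. Ji, J. Xie, Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces, arXiv:2611.06211.
\bibitem{Bi} S. Biebler, Latt\`es maps and the interior of the bifurcation locus, \emph{J. Mod. Dyn.} 15 (2019).
\bibitem{Bu} A. Buium, \emph{Differential function fields and moduli of algebraic varieties}, Lecture Notes in Math. 1226, Springer, 1986.
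\bibitem{DJ} M. Dabija, M. Jonsson, Endomorphisms of the plane preserving a pencil of curves, \emph{Internat. J. Math.} 19 (2008).
\bibitem{DS} T.-C. Dinh, N. Sibony, Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings, in Lecture Notes in Math. 1998, Springer, 2010.
\bibitem{DH} A. Douady, J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, \emph{Acta Math.} 171 (1993).
\bibitem{Du} R. Dujardin, Non-density of stability for holomorphic mappings on $\PP^k$, \emph{J. \'Ec. polytech. Math.} 4 (2017).
\bibitem{DFG} R. Dujardin, C. Favre, T. Gauthier, When do two rational functions have locally biholomorphic Julia sets?, \emph{Trans. Amer. Math. Soc.} 376 (2023).
\bibitem{GTV} T. Gauthier, J. Taflin, G. Vigny, Sparsity of postcritically finite maps of $\PP^k$ and beyond: a complex analytic approach, arXiv:2305.02246.
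\bibitem{GRH} A. Gogolev, F. Rodriguez Hertz, Smooth rigidity for very non-algebraic expanding maps, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem{GT} I. Gorbovickis, J. Taflin, Independence of multipliers in several variables complex dynamics, arXiv:2411.12856.
\bibitem{Gr} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981).
\bibitem{In} P. Ingram, Minimally critical regular endomorphisms of $\mathbb A^N$, arXiv:2006.15365.
\bibitem{JX1} Z. Ji, J. Xie, Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics, \emph{Forum Math. Pi} 11 (2023).
\bibitem{JX2} Z. Ji, J. Xie, Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation, arXiv:2607.12561.
\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
\bibitem{Le} A. Levy, The space of morphisms on projective space, \emph{Acta Arith.} 146 (2011).
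\bibitem{Ly} M. Lyubich, Some typical properties of the dynamics of rational mappings, \emph{Russian Math. Surveys} 38 (1983).
\bibitem{MSS} R. Ma\~n\'e, P. Sad, D. Sullivan, On the dynamics of rational maps, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 16 (1983).
\bibitem{Mc} C. McMullen, Families of rational maps and iterative root-finding algorithms, \emph{Ann. of Math.} 125 (1987).
\bibitem{Se} J.-P. Serre, Analogues k\"ahl\'eriens de certaines conjectures de Weil, \emph{Ann. of Math.} 71 (1960).
\bibitem{Ue} T. Ueda, Fatou sets in complex dynamics on projective spaces, \emph{J. Math. Soc. Japan} 46 (1994).
\end{thebibliography}
\end{document}
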